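\documentclass[hidelinks,11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{lmodern,microtype}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cc}{\mathrm{c}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Hh}{H}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator*{\colim}{colim}

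\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{sit}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Complete subspaces of the moduli space of curves at infinite level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  By a theorem of Diaz, complete subvarieties of the moduli space of smooth curves of genus $g$ have dimension at most $g-2$.
  It has been conjectured that this bound is attained, but the known examples have dimension about $\log_2 g$.
  We prove the analog of the conjecture over $\C_p$ at infinite $p$-power level: for every $g \ge 2$, the maximal dimension of a complete subspace is exactly $g-2$.
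  The extremal subspaces support the class $\lambda_g\lambda_{g-1}$ and meet every subvariety of dimension at least $2g-1$.
  For abelian varieties and curves of compact type, we find complete subspaces of codimension $g$, which do not exist at finite level when $g \ge 3$.
  The proofs use Schubert conditions on Hodge--Tate periods and a maximum principle for towers of Berkovich spaces.
  The conjecture at finite level is not settled here.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

How many moduli can a complete family of smooth curves of genus $g \ge 2$ have?
The question goes back at least to Oort \cite{Oort}, and it is the most direct measure of how far the moduli space $M_g$ is from being affine.
Diaz found the following upper bound.
\begin{thm}[\cite{Diaz}]\label{thm:Diaz}
  In characteristic $0$, every complete subvariety of $M_g$ has dimension at most $g-2$.
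\end{thm}
The number $g-2$ recurs throughout the subject.
Harer's bound $4g-5$ for the rational cohomological dimension of $M_g$ exceeds $\dim M_g$ by $g-2$, and Looijenga's conjecture that $g-1$ affine opens cover $M_g$ would explain both bounds \cite{FL}.
The tautological ring of $M_g$ has its top nonzero piece in degree $g-2$, where it is detected by the evaluation $\alpha \mapsto \int_{\overline{M}_g} \alpha\lambda_g\lambda_{g-1}$ \cite{Looijenga,Faber}.
Thus $\lambda_g\lambda_{g-1}$ behaves as if it were the class of a complete subvariety of dimension $g-2$, and it has been conjectured that such a subvariety exists; see \cite[\S~1]{Choi}.

The available constructions fall far short of this.
Iterated branched covers give complete subvarieties of dimension $d$ for $g \ge 2^{d+1}$ \cite{Zaal}, and for $g \ge 3 \cdot 2^{d-1}$ in odd characteristic \cite{Choi}.
The existence of a complete surface in $M_4$ is open, as is that of a complete surface through a general point of any $M_g$.
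Reinecke \cite{Reinecke} showed that Harer's bound has an explanation in $p$-adic geometry after passing to infinite level.
We show that at infinite level the missing complete families exist as well.

\subsection*{Our results}
Fix a prime $p$ and an integer $N \ge 3$ prime to $p$.
Let $M_g[Np^n]$ be the moduli space of smooth curves of genus $g$ over $\C_p$ with symplectic level-$Np^n$ structure, and let $M_g[Np^\infty]$ be the inverse limit of the associated Berkovich spaces.
For a subvariety $Y \subseteq M_g[N]$, write $Y_\infty$ for its preimage.
A \emph{complete subspace of dimension $k$} is a nonempty compact subset of dimension $k$ that is locally cut out by $\dim Y - k$ analytic equations inside $Y_\infty$, for some irreducible closed subvariety $Y$; see Definition~\ref{defn:complete}.
The preimage of any complete subvariety is an example.
\begin{mainthm}\label{thm:main}
  Let $g \ge 2$.
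  The maximal dimension of a complete subspace of $M_g[Np^\infty]$ is $g-2$.
\end{mainthm}
The subspaces of dimension $g-2$ are explicit.
A point of $M_g[Np^\infty]$ determines a curve together with a basis of the $p$-adic Tate module of its Jacobian.
The Hodge--Tate filtration of the Jacobian is then a Lagrangian subspace of the standard symplectic space of dimension $2g$.
Given an isotropic plane $U \subset \C_p^{2g}$, we consider the locus
\[ Z_U(M) \coloneqq \bigl\{ x \in M_g[Np^\infty] \bigm| \text{the Hodge--Tate filtration of } x \text{ contains } U \bigr\}. \]
We say that a property holds for \emph{generic} $U$ if it holds on a countable intersection of subsets of the isotropic Grassmannian that are open and dense in the $p$-adic topology.
By Baire's theorem, such $U$ are dense.
\begin{mainthm}\label{thm:construction}
  Let $g \ge 2$.
  For a generic isotropic plane $U$, the subset $Z = Z_U(M)$ has the following properties.
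  \begin{enumerate}[label={\upshape(\roman*)}]
    \item\label{it:complete} It is compact of dimension $g-2$ and is locally cut out in $M_g[Np^\infty]$ by $2g-1$ equations.
    \item\label{it:simple} Each curve occurs only finitely often in $Z$, and the Jacobians of the curves in $Z$ have endomorphism ring $\Z$.
    \item\label{it:meets} It meets $Y_\infty$ for every closed subvariety $Y \subseteq M_g[N]$ of dimension at least $2g-1$.
      If $Y$ is irreducible and defined over $\overline{\Q}$, then $Z \cap Y_\infty$ has dimension $\dim Y - (2g-1)$, and is empty when this number is negative.
    \item\label{it:class} Let $\alpha$ be an integral polynomial of degree $g-2$ in the kappa classes with $\int_{\overline{M}_g}\alpha\lambda_g\lambda_{g-1} \ne 0$.
      Then $\alpha$ is nonzero in $\Hh^{2g-4}(Z,\F_\ell)$ for almost all primes $\ell$.
  \end{enumerate}
\end{mainthm}
By \ref{it:meets}, the subspace $Z$ lies over no proper subvariety defined over $\overline{\Q}$, unlike the families obtained from branched covers.
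Part \ref{it:class} says that $Z$ detects the top degree of the tautological ring, as a complete subvariety of class $\lambda_g\lambda_{g-1}$ would.

Using lines in place of planes, we can treat the moduli space $A_g$ of principally polarized abelian varieties and the moduli space $M^{\cc}_g$ of curves of compact type.
\begin{mainthm}\label{thm:Ag}
  Let $g \ge 2$.
  The spaces $A_g[Np^\infty]$ and $M^{\cc}_g[Np^\infty]$ contain complete subspaces of codimension $g$, that is, of dimension $\frac{g(g-1)}{2}$ and $2g-3$, respectively.
\end{mainthm}
\begin{rem}
  In characteristic $p$, the loci of $p$-rank zero in $A_g$ and $M_g^{\cc}$ are complete of codimension $g$.
  Keel and Sadun \cite{KS} proved that there are no such subvarieties in characteristic $0$ when $g \ge 3$.
  For $A_g$, the maximal dimension of a complete subvariety is in fact $\max\{g-1, \lfloor \lfloor g/2 \rfloor^2/4 \rfloor\}$ \cite[Thm.~B]{GMST}.
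  In this respect, infinite level in characteristic $0$ resembles characteristic $p$.
\end{rem}
\begin{rem}\label{rem:limits}
  Our subspaces are not pulled back from any finite level, and we do not prove that Theorem~\ref{thm:Diaz} is sharp for algebraic subvarieties.
  The previous remark rules out a general principle for descending complete subspaces.
  What Theorem~\ref{thm:main} does show is that an improvement of Diaz's bound would require an argument that fails at infinite level.
  Diaz's own method carries over, as we will see in \S~\ref{sect:upper}.
\end{rem}

\subsection*{Strategy of the proof of Theorem~\ref{thm:main}}
For the upper bound, we show in \S~\ref{sect:maximum} that a nonempty compact subset of a tower over a quasi-affine variety $Y$ cannot be locally cut out by fewer than $\dim Y$ equations.
In \S~\ref{sect:upper}, we combine this with a version of the filtrations of Diaz \cite{Diaz} and Looijenga \cite{Looijenga}.

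The lower bound is part \ref{it:complete} of Theorem~\ref{thm:construction}.
The set $Z_U(M)$ is the preimage of a smooth Schubert variety of codimension $2g-1$ under Scholze's Hodge--Tate period map \cite{Scholze}, which supplies the local equations.
Three things remain to be shown.
\begin{enumerate}
  \item \emph{Compactness}.
    The period map extends to a compactification.
    The period of a singular stable curve is preserved by a nonscalar endomorphism of $\Q_p^{2g}$.
    For a curve of compact type this is a projector, and otherwise it is a local monodromy operator.
    The endomorphisms modulo scalars form a compact projective space, so one can choose $U$ outside all Lagrangians preserved by any of them (\S~\ref{subsect:admissible}).
    The model is Drinfeld's upper half plane $\PP^1 \smallsetminus \PP^1(\Q_p)$, whose preimage in the modular curve avoids the cusps.
  \item \emph{Dimension}.
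    The period map is far from flat; see Example~\ref{exmp:rational}.
    We use Abhyankar's inequality and a Baire category argument to show that the preimage of a generic Schubert variety has at most the expected dimension (\S~\ref{subsect:dimension}).
  \item \emph{Nonemptiness}.
    The class of the Schubert variety pulls back to $\lambda_g\lambda_{g-1}$.
    A curvature computation in the spirit of \cite{KS} shows that this class has positive degree on every subvariety of $M_g$ of dimension $2g-1$ (\S~\ref{subsect:class}).
    The period map was used earlier by Esnault and Harris \cite{EH} to study Chern classes of automorphic bundles.
\end{enumerate}

\subsection*{Notation}
A variety is a reduced, separated scheme of finite type over $\C_p$, and $Y^{\an}$ is its Berkovich analytification.
We fix compatible roots of unity in $\C_p$ and omit Tate twists.
We abbreviate $A = A_g[N]$, $M = M_g[N]$, and $M^{\cc} = M^{\cc}_g[N]$; these are smooth, irreducible varieties.
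Let $A^{\ind} \subset A$ be the open locus of abelian varieties that are not products of principally polarized ones.
The Torelli morphism $t \colon M^{\cc} \to A$ is proper \cite[\S~6.1]{Reinecke}, and $t^{-1}(A^{\ind}) = M$.

We fix a smooth, projective toroidal compactification $\overline{A}$ of $A$ \cite{FC}, with Hodge bundle $\E$ and $\lambda_i = c_i(\E)$.
Let $\overline{A}_n$ be the normalization of $\overline{A}$ in $A_g[Np^n]$.
For a variety $Y$ over $\overline{A}$, put
\[ Y_n \coloneqq Y \times_{\overline{A}} \overline{A}_n \qquad \text{and} \qquad Y_\infty \coloneqq \lim_n \, \abs{Y_n^{\an}}. \]
The space $Y_\infty$ is locally compact and Hausdorff, and the maps $Y_\infty \to Y_n^{\an}$ are proper and surjective.
Proper morphisms of varieties induce proper maps at infinite level.
If $Y$ maps to $A$, the covers $Y_n \to Y$ are finite \'etale.

\section{A maximum principle at infinite level}\label{sect:maximum}

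Let $Y$ be a variety over $A$.
For $y \in Y_\infty$, let $\cH(y)$ be the completed union of the residue fields of its images in the $Y_n^{\an}$, and set
\[ d(y) \coloneqq \trdeg\bigl(\widetilde{\cH(y)}/\overline{\F}_p\bigr) + \dim_{\Q}\bigl(\abs{\cH(y)^\times}/\abs{\C_p^\times}\bigr) \otimes \Q. \]
This invariant is unchanged by algebraic extensions and completions, so it can be computed at any finite level.
The \emph{dimension} of a subset of $Y_\infty$ is the supremum of $d$ on it.
For analytic spaces, this is the usual dimension \cite[\S~9.1]{Berkovich}.

Given a strictly affinoid domain $W \subset Y_n^{\an}$, we write $W_{n'}$ for its preimage at level $n'$, where $n \le n' \le \infty$.
Let $\widehat{\cO}(W_\infty)$ be the separated completion of $\colim_{n'} \cO(W_{n'})$ for the supremum seminorm.
Every $f \in \widehat{\cO}(W_\infty)$ defines a continuous function $\abs{f}$ on $W_\infty$.

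\begin{defn}\label{defn:cut}
  A closed subset $Z \subseteq Y_\infty$ is \emph{locally cut out by $c$ equations} if for each $z \in Z$ there are an integer $n$, a strictly affinoid neighborhood $W \subset Y_n^{\an}$ of the image of $z$, and $f_1,\dotsc,f_c \in \widehat{\cO}(W_\infty)$ whose common zero locus is $Z \cap W_\infty$.
\end{defn}
Strictly affinoid domains form a neighborhood basis at every point of the analytification of a variety.
Hence this property passes to the preimage of $Z$ under any morphism of varieties $Y' \to Y$, with the same $c$.

\begin{defn}\label{defn:complete}
  Let $S$ be a variety over $A$.
  A \emph{complete subspace of dimension $k$} of $S_\infty$ is a nonempty compact subset $Z$ of dimension $k$ with the following property: there is an irreducible closed subvariety $Y \subseteq S$ such that $Z$ lies in $Y_\infty$ and is locally cut out there by $\dim Y - k$ equations.
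\end{defn}
\begin{exmp}
  If $Y \subseteq S$ is irreducible and complete, then $Y_\infty$ is a complete subspace of dimension $\dim Y$.
  The condition on the number of equations is essential, because every Berkovich space contains compact subsets of full dimension, such as affinoid domains.
\end{exmp}

For the rest of this section, we work in the following setting.
\begin{sit}\label{sit:cut}
  Let $Y$ be a variety over $A$ whose irreducible components have dimension at least $m$.
  Let $Z \subseteq Y_\infty$ be locally cut out by $c$ equations.
\end{sit}
We first show that $Z$ is locally approximated by analytic subsets at finite level.
\begin{lem}\label{lem:approximation}
  In Situation~\ref{sit:cut}, let $W \subset Y_n^{\an}$ and $f_1,\dotsc,f_c$ be as in Definition~\ref{defn:cut}, and let $K_W \subseteq W$ be the image of $Z \cap W_\infty$.
  Let $\cV \subseteq W$ be an open subset containing $K_W$, and let $W' \subseteq W$ be a strictly affinoid domain meeting $K_W$.
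  Then for some $n' \ge n$, there is a Zariski-closed subspace $\Gamma \subseteq W_{n'}$ whose irreducible components have dimension at least $m-c$ and whose image in $W$ lies in $\cV$ and meets $W'$.
\end{lem}
\begin{proof}
  The preimage of $W \smallsetminus \cV$ in $W_\infty$ is compact and disjoint from $Z$.
  So there is $\varepsilon \in \abs{\C_p^\times}$ such that $\max_i \abs{f_i} > \varepsilon$ on it.
  Choose $n'$ and $f'_i \in \cO(W_{n'})$ with $\abs{f_i - f'_i} \le \varepsilon$ on $W_\infty$.
  The strictly affinoid domain $\{ \max_i \abs{f'_i} \le \varepsilon \} \subseteq W'_{n'}$ contains the image of a point of $Z$.
  Being nonempty, it has a $\C_p$-point $w$.
  Define $\Gamma \subseteq W_{n'}$ by the $c$ equations $f'_i = f'_i(w)$.
  All $\abs{f_i}$ are at most $\varepsilon$ above $\Gamma$, so $\Gamma$ maps to $\cV$.
  The dimension bound is Krull's theorem.
\end{proof}

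\begin{prop}\label{prop:Krull}
  In Situation~\ref{sit:cut}, every nonempty open subset of $Z$ has dimension at least $m-c$.
\end{prop}
\begin{proof}
  We may assume that $k \coloneqq m-c$ is positive.
  Choose $W$ as in Definition~\ref{defn:cut} such that $Z \cap W_\infty$ is nonempty and lies in the given open subset.
  Embed $W$ as a Zariski-closed subspace of a unit polydisc with coordinates $T_1,\dotsc,T_s$.
  Let $G \subset W$ be the set of points that are sent to the Gauss point of the $k$-dimensional unit polydisc by at least one coordinate projection.
  It is closed, and $d \ge k$ on $G$.

  Suppose that $K_W \cap G = \varnothing$.
  Lemma~\ref{lem:approximation} then gives an affinoid $\Gamma$ of dimension at least $k$ that is finite over $W$ and whose image avoids $G$.
  Its reduction $\widetilde{\Gamma}$ has the same dimension and is finite over $\mathbf{A}^s_{\overline{\F}_p}$.
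  Thus $k$ of the coordinates are algebraically independent at some generic point of $\widetilde{\Gamma}$.
  A point of $\Gamma$ with this reduction maps to $G$, a contradiction.
\end{proof}

The next lemma is a non-archimedean form of Bishop's argument for the existence of peak points.
\begin{lem}\label{lem:peak}
  Let $S$ be a quasi-affine variety and $K \subset S^{\an}$ a nonempty compact subset.
  There is $x \in K$ such that for every open neighborhood $\cU$ of $x$, some $P \in \cO(S)$ satisfies $\abs{P(x)} > 0$ and $\abs{P} \le \frac12\abs{P(x)}$ on $K \smallsetminus \cU$.
\end{lem}
\begin{proof}
  Call a nonempty closed subset $F \subseteq K$ \emph{exposed} if for each open $\cU \supseteq F$ and each $\varepsilon > 0$, there are $P \in \cO(S)$ and $\mu > 0$ with
  \[ \abs{P} = \mu \text{ on } F, \qquad \abs{P} \le (1+\varepsilon)\mu \text{ on } K, \qquad \abs{P} \le \varepsilon\mu \text{ on } K \smallsetminus \cU. \]
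  The set $K$ is exposed.
  So is the intersection of a chain of exposed sets, because each of its neighborhoods contains a member of the chain.
  By Zorn's lemma, there is a minimal exposed set $F$.
  It suffices to show that $F$ is a point.

  Suppose not.
  As $S$ is quasi-affine, there is $Q \in \cO(S)$ such that $\abs{Q}$ is not constant on $F$.
  Let $F' \subsetneq F$ be the set where $\abs{Q}$ attains its maximum $\kappa$ over $F$.
  We show that $F'$ is exposed, contradicting minimality.
  Let $\cU' \supseteq F'$ be open and $0 < \varepsilon < 1$.
  After replacing $Q$ and $\kappa$ by a power, we have $\abs{Q} < \varepsilon\kappa/2$ on $F \smallsetminus \cU'$.
  Then
  \[ \cU \coloneqq \bigl\{ \abs{Q} < \varepsilon\kappa/2 \bigr\} \cup \bigl( \cU' \cap \{ \abs{Q} < (1+\varepsilon/2)\kappa \} \bigr) \]
  is a neighborhood of $F$.
  Choose $P$ and $\mu$ for the data $F$, $\cU$, and $\delta > 0$.
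  The function $\abs{PQ}$ equals $\mu\kappa$ on $F'$.
  It is at most $(1+\delta)(1+\varepsilon/2)\mu\kappa$ on $K \cap \cU$, at most $(1+\delta)\varepsilon\mu\kappa/2$ on $K \cap (\cU \smallsetminus \cU')$, and at most $\delta\mu\max_K\abs{Q}$ on $K \smallsetminus \cU$.
  For small $\delta$, the product $PQ$ therefore has the required properties.
\end{proof}

\begin{thm}[Maximum principle]\label{thm:maximum}
  In Situation~\ref{sit:cut}, assume that $Y$ is quasi-affine and that $Z$ is compact and nonempty.
  Then $c \ge m$.
\end{thm}
\begin{proof}
  Suppose $c < m$.
  By compactness, there is a level $n$ at which the image $K \subset Y_n^{\an}$ of $Z$ is covered by the topological interiors of domains as in Definition~\ref{defn:cut}.
  Apply Lemma~\ref{lem:peak} to the quasi-affine variety $Y_n$.
  Let $W$ be one of these domains whose interior $W^\circ$ contains the resulting point $x$.
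  There are $P \in \cO(Y_n)$ and $\rho \in \abs{\C_p^\times}$ with $\abs{P(x)} \ge \rho$ and $\abs{P} < \rho$ on $K \smallsetminus W^\circ$.
  Apply Lemma~\ref{lem:approximation} to the subsets $\cV = W^\circ \cup \{\abs{P} < \rho\}$ and $W' = \{\abs{P} \ge \rho\}$ of $W$.
  We obtain an affinoid $\Gamma \subseteq W_{n'}$ without zero-dimensional components such that $\max_\Gamma \abs{P} \ge \rho$ and every point of $\Gamma$ with $\abs{P} \ge \rho$ lies over $W^\circ$.

  The maximum of $\abs{P}$ on $\Gamma$ is attained at a point $\gamma$ of the Shilov boundary.
  This point reduces to a generic point of $\widetilde{\Gamma}$ \cite[Prop.~2.4.4]{Berkovich}.
  On the other hand, $\gamma$ lies in the topological interior of $W_{n'}$ in the boundaryless space $Y_{n'}^{\an}$.
  Hence it lies in the relative interior of $\Gamma$ over $\C_p$ and reduces to a closed point \cite[\S~2.5, Prop.~3.1.3, Thm.~3.4.1]{Berkovich}.
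  So $\widetilde{\Gamma}$ has an isolated point and $\Gamma$ has a zero-dimensional component, which is absurd.
\end{proof}

\section{Dimension bounds from rational functions}\label{sect:upper}

In this section, we extend Theorem~\ref{thm:Diaz} to infinite level.
\begin{thm}\label{thm:upper}
  Let $Y \subseteq M$ be an irreducible closed subvariety.
  If a nonempty compact subset $Z \subseteq Y_\infty$ is locally cut out by $c$ equations, then $\dim Y - c \le g-2$.
\end{thm}
Following \cite{Diaz,Looijenga}, we sort curves by the least number of distinct zeros and poles of a function of bounded degree.
The two lemmas below are variants of statements in those papers, and we prove them in the form we need.

A \emph{profile of length $j$} is a tuple $a = (a_1,\dotsc,a_j)$ of nonzero integers with $\sum a_i = 0$, $\sum\abs{a_i} \le 4g+4$, and $2 \le j \le 2g+2$.
Let $H_a$ be the variety of tuples $(X,x_1,\dotsc,x_j)$ in which $X \in M$ and the $x_i$ are distinct points of $X$ such that $\sum a_ix_i$ is principal.
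Let $\overline{H}_a$ be its closure in the $j$-th fiber power of the universal curve; it is proper over $M$.
Every curve carries a nonconstant function of degree at most $g+1$, so the images of the $H_a$ cover $M$.

\begin{lem}\label{lem:quasi-affine}
  The variety $H_a$ is quasi-affine.
\end{lem}
\begin{proof}
  Zariski-locally on $H_a$, there is a function $f$ on the universal curve with divisor $\sum a_ix_i$, unique up to a unit on the base.
  The relative differential $df/f$ has a simple pole at each $x_i$.
  Its zero divisor is thus finite flat of degree $e = 2g-2+j$ and disjoint from the $x_i$.
  Let $T^e + b_1T^{e-1} + \dotsb + b_e$ be the characteristic polynomial of $f$ on this divisor.
  Then $b_e$ is a unit, and the functions $b_i^e/b_e^i$ do not depend on the choice of $f$.
  They define a morphism $H_a \to \mathbf{A}^e$.

  At each point we may rescale $f$ so that $b_e = 1$.
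  On a fiber of the morphism, this leaves finitely many possibilities for the branch locus of $f$, and hence finitely many for the cover $f \colon X \to \PP^1$ by Riemann's existence theorem.
  So $H_a \to \mathbf{A}^e$ is quasi-finite, and we conclude by Zariski's main theorem.
\end{proof}

\begin{lem}\label{lem:boundary}
  Every curve in the image of $\overline{H}_a \smallsetminus H_a$ lies in the image of $H_{a'}$ for some profile $a'$ shorter than $a$.
\end{lem}
\begin{proof}
  The images are constructible, so it is enough to treat a $\C_p$-point of $\overline{H}_a \smallsetminus H_a$.
  Such a point is the special fiber $X_0$ of a smooth family $X$ over $\C_p[[\tau]]$ with sections $x_1,\dotsc,x_j$ whose generic fiber lies in $H_a$.
  Write $\sum x_i(0) = \sum_{l=1}^s \mu_ly_l$ with distinct points $y_l$.
  Then $\sum \mu_l = j$ and $s < j$.
  There is a rational function $f$ on the scheme $X$ with divisor $\sum a_ix_i$.
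  If its restriction to $X_0$ is nonconstant, the divisor of this restriction gives a shorter profile.

  Assume that the restriction is constant.
  Choose a section $z$ disjoint from the $x_i$ and divide $f$ by the unit $f(z)$.
  Then $f = 1 + \tau^\nu h$ with $\nu \ge 1$, where $h$ is regular away from the $x_i$ and has nonzero restriction $h_0$ to $X_0$.
  Since $h_0$ vanishes at $z(0)$, it is not constant.
  The relative differential
  \[ \tau^{-\nu}\,df/f = dh/f \]
  has simple poles along the $x_i$ and is regular along all other prime divisors, including $X_0$.
  Hence its restriction $dh_0$ is a section of $\omega_{X_0}(\sum \mu_ly_l)$.
  So $h_0$ has a pole of order at most $\mu_l - 1$ at $y_l$ and no other poles, and $\deg h_0 \le j-s$.
  As $g \ge 2$, the form $dh_0$ has a zero $w$.
  The function $h_0 - h_0(w)$ has at most $j-s-1$ distinct zeros and at most $s$ distinct poles.
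  Its degree is less than $2g+2$, so its divisor gives a profile of length at most $j-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
  Choose a profile $a$ of minimal length $j$ such that the image of $H_a^{\an}$ in $M^{\an}$ meets the image of $Z$.
  The preimage $Z'$ of $Z$ in $(\overline{H}_a \times_M Y)_\infty$ is nonempty and compact.
  By Lemma~\ref{lem:boundary} and the minimality of $j$, it lies over $Y' \coloneqq (H_a \times_M Y)_{\mathrm{red}}$.
  This variety is closed in $H_a$, hence quasi-affine by Lemma~\ref{lem:quasi-affine}.

  The space of $j$-pointed curves over $Y$ is irreducible of dimension $\dim Y + j$.
  In it, $Y'$ is the locus where a section of the relative Jacobian vanishes, which is locally defined by $g$ equations.
  So the components of $Y'$ have dimension at least $\dim Y + j - g \ge \dim Y - (g-2)$.
  Since $Z'$ is locally cut out in $Y'_\infty$ by $c$ equations, Theorem~\ref{thm:maximum} gives $c \ge \dim Y - (g-2)$.
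\end{proof}

\section{Compactness from the Hodge--Tate period map}\label{sect:HT}

\subsection{The period map}
Let $V = \Q_p^{2g}$ with its standard symplectic form $\psi$.
Let $\LG$ be the Lagrangian Grassmannian of $V \otimes \C_p$ and $\mathscr{Q}$ its tautological quotient bundle.
We use the following results of Scholze \cite[Thm.~III.3.18]{Scholze} and Pilloni--Stroh \cite[Thm.~0.4, \S~1]{PS}; see also \cite{DRW}.
\begin{thm}\label{thm:HT}
  There is a perfectoid space $\mathscr{A} \sim \lim_n \overline{A}_n^{\mathrm{ad}}$ with an $\Sp_{2g}(\Z_p)$-equivariant morphism $\pi \colon \mathscr{A} \to \LG^{\mathrm{ad}}$, which induces a continuous map $\pi \colon \overline{A}_\infty \to \LG^{\an}$.
  It has the following properties.
  \begin{enumerate}[label={\upshape(\roman*)}]
    \item\label{HT:points} A geometric point over $A$, given by an abelian variety $B$ with a basis of $T_pB$, is sent to the Hodge--Tate filtration $\Lie B$.
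      This subspace is functorial in $B$.
    \item\label{HT:bundle} The bundle $\pi^*\mathscr{Q}$ is isomorphic to the pullback of $\E$.
    \item\label{HT:functions} Let $z \in A_\infty$.
      There are an open Schubert cell $O \subset \LG$ and, for some $n$, a strictly affinoid neighborhood $W \subset A_n^{\an}$ of the image of $z$ such that $\pi(W_\infty) \subset O^{\an}$ and the regular functions on $O$ pull back to elements of $\widehat{\cO}(W_\infty)$.
  \end{enumerate}
\end{thm}
Let us explain how \ref{HT:functions} is contained in Scholze's theorem.
The map $\pi$ factors through the minimal compactification at infinite level, where it is equivariant for the action of $\Sp_{2g}(\Q_p)$ on the tower.
There, the preimage of the unit polydisc in a standard open cell comes from an affinoid at finite level, and the functions from finite level are dense in its ring of functions.
The same then holds for the $\Sp_{2g}(\Q_p)$-translates of this polydisc.
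They include polydiscs of arbitrarily large radius in each standard open cell, so their interiors cover $\LG^{\an}$.

For $r \in \{1,2\}$, let $\IG_r$ be the Grassmannian of isotropic subspaces of dimension $r$.
Set $c_1 \coloneqq g$ and $c_2 \coloneqq 2g-1$, so that
\begin{equation}\label{eqn:dimension}
  \dim \IG_r = r(g-r) + c_r.
\end{equation}
For $U \in \IG_r(\C_p)$, the Schubert variety $\Omega_U \coloneqq \{ L \in \LG \mid L \supseteq U \}$ is the Lagrangian Grassmannian of $U^\perp/U$.
It is smooth of codimension $c_r$.
\begin{defn}
  For a variety $Y$ over $\overline{A}$, let $Z_U(Y) \subseteq Y_\infty$ be the preimage of $\Omega_U^{\an}$ under the composition of $Y_\infty \to \overline{A}_\infty$ with $\pi$.
\end{defn}
\begin{lem}\label{lem:equations}
  If $Y$ is a variety over $A$, then $Z_U(Y)$ is locally cut out by $c_r$ equations.
\end{lem}
\begin{proof}
  An open cell $O \subset \LG$ is an affine space parametrizing the graphs of symmetric matrices.
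  If $\Omega_U$ meets $O$, the intersection is an affine-linear subspace of codimension $c_r$.
  The case $Y = A$ thus follows from Theorem~\ref{thm:HT}.\ref{HT:functions}, and the general case by pullback.
\end{proof}

\subsection{Admissible subspaces}\label{subsect:admissible}

A bilinear form on $V$ vanishes on every line if and only if it is alternating.
It vanishes on every isotropic plane if and only if it is a multiple of $\psi$.
Indeed, if $\psi(e\,\cdot,\cdot)$ has the latter property, then $ev \in (v^\perp)^\perp$ for all $v$, so $e$ is a scalar.
\begin{defn}\label{defn:admissible}
  A subspace $U \in \IG_r(\C_p)$ is \emph{admissible} if every bilinear form $V \times V \to \Q_p$ whose extension to $\C_p$ vanishes on $U \times U$ is alternating (if $r=1$), respectively a multiple of $\psi$ (if $r=2$).
\end{defn}
\begin{lem}\label{lem:admissible}
  The admissible subspaces form an open and dense subset of $\IG_r(\C_p)$.
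\end{lem}
\begin{proof}
  Let $R$ be the $\Q_p$-vector space of bilinear forms on $V$ modulo those allowed in Definition~\ref{defn:admissible}.
  The set of inadmissible subspaces is the projection of a closed subset of $\PP(R)(\Q_p) \times \IG_r(\C_p)$.
  It is closed because the first factor is compact.

  Each nonzero element of $R$ defines a proper closed subvariety of $\IG_r$ over $\Q_p$.
  Hence a point of a standard open cell of $\IG_r$ is admissible if its coordinates are algebraically independent over $\Q_p$.
  Such points exist because $\C_p$ has infinite transcendence degree over $\Q_p$.
  Translating by vectors over $\overline{\Q}_p$ shows that they are dense.
\end{proof}

\begin{prop}\label{prop:compact}
  Let $U \in \IG_r(\C_p)$ be admissible.
  \begin{enumerate}[label={\upshape(\roman*)}]
    \item\label{cpt:boundary} The compact set $Z_U(\overline{A})$ lies over $A$.
    \item\label{cpt:simple} If $r = 2$, the abelian variety attached to any geometric point of $Z_U(\overline{A})$ has endomorphism ring $\Z$.
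      In particular, $Z_U(\overline{A})$ lies over $A^{\ind}$.
    \item\label{cpt:finite} If $r = 2$, at most two geometric points of $Z_U(\overline{A})$ lie over a given geometric point of $A$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Let $x$ be a point of $Z_U(\overline{A})$ with values in a complete, algebraically closed extension $F$ of $\C_p$, and let $L = \pi(x) \subset V \otimes F$.
  If $e \in \End(V)$ satisfies $eU \subseteq L$, then the form $\psi(e\,\cdot,\cdot)$ vanishes on $U \times U$, because $L$ is isotropic and contains $U$.
  We apply this three times.

  \ref{cpt:boundary}.
  Suppose that $x$ lies over a boundary divisor $D \subset \overline{A}$.
  The local monodromy around $D$ is an element $1 + \nu \in \Sp_{2g}(\Z)$ with $\nu \ne 0$ and $\nu^2 = 0$ \cite[Ch.~IV]{FC}.
  It lies in the inertia groups of a compatible system of prime divisors $D_n \subset \overline{A}_n$ over $D$, so it fixes each $D_n$ pointwise.
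  The map $\lim_n D_n(F) \to D(F)$ is surjective, and $\Sp_{2g}(\Z_p)$ acts transitively on the fibers of $\lim_n \overline{A}_n(F) \to \overline{A}(F)$.
  Therefore, a conjugate $1+\nu'$ of $1+\nu$ in $\Sp_{2g}(\Z_p)$ fixes $x$.
  By equivariance, $\nu'L \subseteq L$.
  The adjoint of $1+\nu'$ is its inverse $1-\nu'$, so the nonzero form $\psi(\nu'\,\cdot,\cdot)$ is symmetric.
  It vanishes on $U \times U$, which contradicts admissibility.

  \ref{cpt:simple}.
  Let $B$ be the abelian variety attached to $x$.
  Its endomorphisms preserve $L$ by Theorem~\ref{thm:HT}.\ref{HT:points}.
  By admissibility, they act on $V$ as scalars.
  Since $\End(B) \otimes \Q_p \to \End(V)$ is injective, $\End(B) = \Z$.

  \ref{cpt:finite}.
  Any other point over the same point of $A(F)$ is $\gamma x$ for some $\gamma \in \Sp_{2g}(\Z_p)$.
  If it lies in $Z_U(\overline{A})$, then $\gamma^{-1}U \subseteq L$.
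  So $\gamma$ is a scalar, and $\gamma = \pm 1$.
\end{proof}

\subsection{The generic dimension}\label{subsect:dimension}

The next statement replaces Kleiman's transversality theorem.
\begin{prop}\label{prop:dimension}
  Let $Y$ be a variety of dimension $m$ over $A$.
  For generic $U \in \IG_r(\C_p)$, we have $\dim Z_U(Y) \le m - c_r$, and $Z_U(Y) = \varnothing$ if $m < c_r$.
\end{prop}
\begin{proof}
  Put $k \coloneqq \max\{m - c_r + 1,0\}$.
  We must show that $Z_U(Y)$ has no point with $d \ge k$ for generic $U$.
  Recall that a point of the torus $\Gm^{k,\an}$ over a complete valued field is \emph{monomial} if it satisfies
  \begin{equation}\label{eqn:monomial}
    \Bigl\lvert \sum_I b_IT^I \Bigr\rvert = \max_I\, \abs{b_IT^I}
  \end{equation}
  for all Laurent polynomials over that field.

  We first reduce to countably many conditions.
  Cover $Y$ by finitely many affine opens and choose finitely many generators for each coordinate ring.
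  If $y \in Y^{\an}$ has $d(y) \ge k$, some tuple $(a_1,\dotsc,a_k)$ in $\cH(y)^\times$ defines a monomial point over $\C_p$.
  So does every tuple $(a'_i)$ with $\abs{a'_i - a_i} < \abs{a_i}$.
  By density, we can take the $a_i'$ to be rational functions in the chosen generators with coefficients in $\overline{\Q}$.
  The analytification of a variety is a countable union of compact sets.
  Hence there are countably many pairs $(K,\varphi)$, consisting of a compact subset $K \subset Y^{\an}$ and a morphism $\varphi$ from a Zariski neighborhood of $K$ to $\Gm^k$, with the following property.
  For each $y$ with $d(y) \ge k$, there is a pair such that $y \in K$ and $\varphi(y)$ is monomial.

  Fix one such pair.
  Let $\Sigma \subset (\Gm^k \times \IG_r)^{\an}$ be the set of points that are monomial in their fiber over $\IG_r^{\an}$.
  It is closed, since over an affine open of $\IG_r$ it is defined by \eqref{eqn:monomial} with regular functions as coefficients.
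  For $z \in (Y \times \IG_r)_\infty$, denote its two projections by $y \in Y_\infty$ and $u \in \IG_r^{\an}$.
  Let $\Xi$ be the set of $z$ such that
  \begin{itemize}
    \item $y$ lies over $K$,
    \item the isotropic subspace defined by $z$ is contained in the Lagrangian $\pi(y)$, and
    \item $\varphi \times \mathrm{id}$ maps $z$ to $\Sigma$.
  \end{itemize}
  This set is compact, so its image $\Theta \subseteq \IG_r^{\an}$ is closed.
  If $Z_U(Y)$ contains a point over $K$ at which $\varphi$ is monomial, then $U \in \Theta$.
  It thus suffices to show that $\Theta \cap \IG_r(\C_p)$ has empty interior.

  Let $z \in \Xi$.
  The third condition gives $d(z) \ge d(u) + k$.
  The Lagrangian $\pi(y)$ is defined over $\cH(y)$, and the second condition makes $z$ a point of its Grassmannian of $r$-planes.
  By Abhyankar's inequality, $d(z) \le d(y) + r(g-r) \le m + r(g-r)$.
  Together with \eqref{eqn:dimension}, this yields $d(u) < \dim \IG_r$.
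  If $\Theta$ contained all $\C_p$-points of a closed polydisc of full dimension, it would contain its Gauss point, at which $d = \dim \IG_r$.
  This is impossible.
\end{proof}

\section{Complete subspaces of moduli spaces of curves}\label{sect:curves}

\subsection{The class \texorpdfstring{$\lambda_g\lambda_{g-1}$}{lambda g lambda g-1}}\label{subsect:class}

Let $U \in \IG_2(\C_p)$, with basis $u_1,u_2$.
The vector $u_1$ defines a section of $\mathscr{Q}$ that vanishes transversally along $\{L \ni u_1\}$.
On this locus, $u_2$ is a section of the kernel of the surjection $\psi(u_1,\cdot) \colon \mathscr{Q} \to \cO$, and it vanishes transversally along $\Omega_U$.
Hence
\begin{equation}\label{eqn:class}
  [\Omega_U] = c_g(\mathscr{Q})\,c_{g-1}(\mathscr{Q}).
\end{equation}

An open subset of $Y_\infty$ defines an open subdiamond of $\lim_n Y_n^\lozenge$ and so has \'etale cohomology groups.
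For a compact subset $Z \subseteq Y_\infty$, we let $\Hh^*(Z,\F_\ell)$ be the colimit of these groups over all open neighborhoods of $Z$.
\begin{prop}\label{prop:support}
  Let $Y$ be an irreducible projective variety of dimension $m$ over $\overline{A}$, and let $\ell$ be a prime not dividing $\abs{\Sp_{2g}(\F_p)}$.
  Suppose that $\alpha \in \Hh^{2(m-2g+1)}(Y,\F_\ell)$ satisfies $\int_Y \alpha\lambda_g\lambda_{g-1} \ne 0$.
  Then for every $U \in \IG_2(\C_p)$, the image of $\alpha$ in $\Hh^*(Z_U(Y),\F_\ell)$ is nonzero.
  In particular, $Z_U(Y)$ is nonempty.
\end{prop}
\begin{proof}
  By \eqref{eqn:class}, the class $c_g(\mathscr{Q})c_{g-1}(\mathscr{Q})$ vanishes on $\LG \smallsetminus \Omega_U$.
  By Theorem~\ref{thm:HT}.\ref{HT:bundle} and the functoriality of Chern classes, $\lambda_g\lambda_{g-1}$ vanishes on $Y_\infty \smallsetminus Z_U(Y)$.
  Suppose that $\alpha$ vanishes on a neighborhood of $Z_U(Y)$.
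  These two open sets cover $Y_\infty$, so $\alpha\lambda_g\lambda_{g-1}$ is zero in
  \[ \Hh^{2m}(Y_\infty,\F_\ell) = \colim_n \Hh^{2m}(Y_n,\F_\ell). \]
  The equality is \cite[Prop.~14.9]{Diamonds} combined with the comparison of algebraic and analytic \'etale cohomology.
  So the product vanishes on some $Y_n$.
  Let $Y' \subseteq Y_n$ be a reduced irreducible component dominating $Y$.
  Since $\overline{A}$ is the quotient of $\overline{A}_n$ by $\Sp_{2g}(\Z/p^n)$, the degree of $Y' \to Y$ divides the order of this group and is prime to $\ell$.
  Integrating over $Y'$ gives $\int_Y \alpha\lambda_g\lambda_{g-1} = 0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:positive}
  Let $Y \subseteq M$ be an irreducible closed subvariety of dimension $2g-1$.
  Let $\overline{Y}$ be a projective compactification of $Y$ to which $t$ extends as a morphism to $\overline{A}$.
  Then $\int_{\overline{Y}} \lambda_g\lambda_{g-1} > 0$.
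\end{prop}
\begin{proof}
  The statement is algebraic, so we may work over $\C$.
  Let $Y^\circ$ be the smooth locus of $Y$, and let $P \to Y^\circ$ be the Grassmann bundle of planes in $\E^\vee$.
  Its dimension is $4g-5 = \dim \IG_2$.
  Let $\xi$ be the first Chern form of the Pl\"ucker line bundle on $P$ for the metric induced by the Hodge metric.
  We claim that
  \begin{equation}\label{eqn:integral}
    \int_P \xi^{4g-5} = \delta \int_{\overline{Y}} \lambda_g\lambda_{g-1},
  \end{equation}
  where $\delta > 0$ is the Pl\"ucker degree of $\IG_2$.

  For any vector bundle of rank $g$, the pushforward of the $(4g-5)$-th power of the Pl\"ucker class is a universal polynomial $\Phi$ in the Chern classes.
  The same formula holds for Chern forms \cite{DF}.
  The Hodge metric is good in the sense of Mumford \cite{Mumford}, and it stays good after pullback to a log resolution of $\overline{Y}$.
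  So the left side of \eqref{eqn:integral} equals $\int_{\overline{Y}} \Phi(\lambda_1,\dotsc,\lambda_g)$.
  To identify $\Phi$, consider the bundle $\mathscr{Q}$ on $\LG$, whose dual is the tautological subbundle.
  The Grassmann bundle is then the flag variety $\{U \subseteq L\}$, and the Pl\"ucker class is pulled back from $\IG_2$.
  Hence $\Phi(\mathscr{Q}) = \delta[\Omega_U] = \delta\, c_g(\mathscr{Q})c_{g-1}(\mathscr{Q})$.
  All relations among the $c_i(\mathscr{Q})$ in $\Hh^*(\LG,\Q)$ follow from $c(\mathscr{Q})c(\mathscr{Q}^\vee) = 1$.
  This identity holds for $\E$ on $\overline{A}$ as well \cite{EV}, which proves \eqref{eqn:integral}.

  We now show that the integrand is nonnegative and not identically zero.
  Via the Hodge metric, a point of $P$ corresponds to a curve $X \in Y^\circ$ and a plane $\Pi \subseteq \Hh^0(X,\omega_X)$.
  The Chern connection splits the tangent space of $P$ into a vertical and a horizontal part, which are orthogonal for $\xi$.
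  On the vertical part, $\xi$ is positive definite.
  By Griffiths's curvature formula, its value on the horizontal lift of $v \in T_XY \subseteq \Hh^1(X,T_X)$ is a positive multiple of
  \[ \lVert v \cup \eta_1 \rVert^2 + \lVert v \cup \eta_2 \rVert^2, \]
  where $\eta_1,\eta_2$ is an orthonormal basis of $\Pi$ and $v \cup \eta_i \in \Hh^1(X,\cO_X)$.
  So $\xi$ is semipositive.
  By Serre duality, it is positive definite at $(X,\Pi)$ provided that
  \begin{equation}\label{eqn:multiplication}
    \Pi \otimes \Hh^0(\omega_X) \to \Hh^0(\omega_X^2) \to T^*_XY
  \end{equation}
  is surjective.
  It suffices to find one such pair.

  Suppose that $Y^\circ$ contains a non-hyperelliptic curve $X$.
  The kernel $R$ of $\Hh^0(\omega_X^2) \to T^*_XY$ has dimension $g-2$.
  Let $D$ be a general effective divisor of degree $g-2$.
  Then $R \cap \Hh^0(\omega_X^2(-D)) = 0$ and $h^0(D) = 1$.
  By the general position theorem for the canonical curve, $\Pi \coloneqq \Hh^0(\omega_X(-D))$ is a base-point-free pencil in $\omega_X(-D)$ \cite[\S~III.1]{ACGH}.
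  The base-point-free pencil trick \cite[\S~III.3]{ACGH} identifies the kernel of $\Pi \otimes \Hh^0(\omega_X) \to \Hh^0(\omega_X^2(-D))$ with $\Hh^0(\cO_X(D))$.
  The image therefore has dimension $2g-1$ and meets $R$ trivially, so \eqref{eqn:multiplication} is surjective.

  Otherwise, $Y$ is a component of the hyperelliptic locus.
  Then $\Hh^0(\omega_X)$ is the space of binary forms of degree $g-1$.
  The cotangent space $T^*_XY$ is the space of invariant quadratic differentials, which are the binary forms of degree $2g-2$.
  In this case \eqref{eqn:multiplication} is surjective for $\Pi = \langle x^{g-1},y^{g-1} \rangle$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
  There are countably many irreducible closed subvarieties of $M$ defined over $\overline{\Q}$, among them $M$ itself.
  By Lemma~\ref{lem:admissible}, a generic plane $U$ is admissible and satisfies the conclusion of Proposition~\ref{prop:dimension} for all of them.
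  Fix such a $U$.
  The compact set $Z_U(\overline{A})$ lies over $A^{\ind}$ by Proposition~\ref{prop:compact}, and $M \to A^{\ind}$ is proper.
  Hence $Z = Z_U(M)$ is compact.
  It is locally cut out by $2g-1$ equations by Lemma~\ref{lem:equations}.
  Part \ref{it:simple} follows from parts \ref{cpt:simple} and \ref{cpt:finite} of Proposition~\ref{prop:compact}.

  For the first assertion of \ref{it:meets}, we may assume that $Y$ is irreducible of dimension $2g-1$.
  Choose $\overline{Y}$ as in Proposition~\ref{prop:positive}.
  Proposition~\ref{prop:support} with $\alpha = 1$ and $\ell$ large shows that $Z_U(\overline{Y}) \ne \varnothing$.
  Since $Y \to A^{\ind}$ is proper, no point of $\overline{Y} \smallsetminus Y$ maps to $A^{\ind}$.
  So $Z \cap Y_\infty = Z_U(\overline{Y})$ is nonempty.
  The second assertion now follows from Proposition~\ref{prop:Krull} and Proposition~\ref{prop:dimension}.
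  Taking $Y = M$ completes the proof of \ref{it:complete}.

  For \ref{it:class}, choose an alteration $Y \to M$ and a normal projective compactification $\overline{Y}$ of $Y$ such that the universal curve extends to a stable curve over $\overline{Y}$ and the Torelli morphism extends to $\overline{Y} \to \overline{A}$.
  Semi-abelian extensions over a normal base are unique, so the Hodge bundle of this stable curve is the pullback of $\E$.
  Thus $\int_{\overline{Y}}\alpha\lambda_g\lambda_{g-1}$ is a nonzero integer.
  By Proposition~\ref{prop:support}, the class $\alpha$ is nonzero on $Z_U(\overline{Y})$ for almost all $\ell$.
  As before, $Z_U(\overline{Y})$ lies over $Y$, so it maps to $Z$.
  Therefore, $\alpha$ is nonzero on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Complete subspaces of $M_g[Np^\infty]$ have dimension at most $g-2$ by Theorem~\ref{thm:upper}.
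  Theorem~\ref{thm:construction}.\ref{it:complete} provides one of dimension $g-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ag}]
  Let $U$ be an admissible line that satisfies the conclusion of Proposition~\ref{prop:dimension} for $A$ and $M^{\cc}$.
  The sets $Z_U(A)$ and $Z_U(M^{\cc})$ are compact by Proposition~\ref{prop:compact}.\ref{cpt:boundary} and the properness of $t$.
  They are locally cut out by $g$ equations by Lemma~\ref{lem:equations}.

  To see that they are nonempty, choose any isotropic plane $U' \supset U$ and any $\overline{Y}$ as in Proposition~\ref{prop:positive}.
  Then $Z_U(\overline{Y}) \supseteq Z_{U'}(\overline{Y})$ is nonempty by Proposition~\ref{prop:support}.
  Its image in $\overline{A}^{\an}$ lies over $A$ and over the closure of $t(M)$, hence over $t(M^{\cc})$.
  So $Z_U(A)$ and $Z_U(M^{\cc})$ are nonempty.
  They have codimension $g$ by Proposition~\ref{prop:Krull} and the choice of $U$.
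\end{proof}

We close by showing that some hypothesis on $U$ is necessary.
\begin{exmp}\label{exmp:rational}
  Let $U$ be an isotropic plane defined over $\Q_p$.
  If an abelian variety has good ordinary reduction, its Hodge--Tate filtration is spanned by the Tate module of the multiplicative part of its $p$-divisible group.
  It is thus defined over $\Q_p$.
  As $\Sp_{2g}(\Z_p)$ acts transitively on the Lagrangians of $V$, every curve with good ordinary reduction lifts to a point of $Z_U(M)$.
  So $Z_U(M)$ has the full dimension $3g-3$, although it is locally cut out by $2g-1$ equations.
  Moreover, $Z_U(\overline{A})$ contains a point over every product of elliptic curves with good ordinary reduction.
  The conclusions of Proposition~\ref{prop:compact} and Proposition~\ref{prop:dimension} therefore both fail for such $U$.
\end{exmp}

\end{document}
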